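\documentclass[11pt]{amsart}

\usepackage{amssymb, amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{remark}
\newtheorem*{Notation}{Notation}

\numberwithin{equation}{section}

\newcommand{\Order}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\pair}[2]{\langle #1, #2 \rangle}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\res}{res}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\title[Tate-Shafarevich groups of Jacobians]
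	{The inverse problem for Tate-Shafarevich groups of Jacobians
	and Brauer groups of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the finite Tate-Shafarevich groups of Jacobians over $\F_{q}(t)$,
together with their Cassels-Tate pairings: for every $q$, every finite abelian
group with a perfect skew-symmetric pairing occurs. This is the converse of a
theorem of Poonen and Stoll. We also show that the finite Brauer groups of smooth
projective surfaces over $\F_{q}$ are exactly the groups $H \times H$.
\end{abstract}

\maketitle


\section{Introduction}

Let $k = \F_{q}$ be a finite field, and let $Y$ be a smooth projective
geometrically connected curve of genus $g$ over $K = k(t)$, with Jacobian $J$.
If the Tate-Shafarevich group $\Sha(J)$ is finite, then the canonical polarization
turns the Cassels-Tate pairing into a perfect skew-symmetric pairing
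	\[
		\pair{\;}{\;} \colon \Sha(J) \times \Sha(J) \to \Q / \Z.
	\]
Poonen and Stoll \cite{PS99} discovered that it need not be alternating.
They proved that $\pair{x}{x} = \pair{x}{c}$, where $c$ is the class of
$\Pic^{g-1}_{Y/K}$, and that $\Sha(J)$ has the form $H \times H$ or
$H \times H \times \Z/2$. The inverse problem asks which groups and which
pairings actually occur. We show that all of them do.

\begin{Thm} \label{mainthm}
Let $k$ be any finite field, and let $B$ be a finite abelian group with a perfect
skew-symmetric pairing $B \times B \to \Q/\Z$. Then there are curves $Y$ over
$k(t)$, of arbitrarily large genus, with an isomorphism
	\[
		\Sha(J) \cong B
	\]
carrying the Cassels-Tate pairing to the given pairing.
\end{Thm}

The finiteness of $\Sha(J)$ is part of the assertion, and the order of $B$ may be
divisible by the characteristic. In particular, the finite Tate-Shafarevich groups
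of Jacobians over $k(t)$ are exactly the groups $H \times H$ and
$H \times H \times \Z/2$, and the class $c$ can be non-zero and divisible by any
given power of $2$. The alternating part of $B$ is supplied by the solution of the
corresponding problem for Brauer groups.

\begin{Thm} \label{thmbrauer}
Let $k$ be any finite field. A finite abelian group is isomorphic to the Brauer
group of a smooth projective geometrically connected surface over $k$ if and only
if it has the form $H \times H$.
\end{Thm}

The ``only if'' part is known: Liu, Lorenzini and Raynaud \cite{LLR05} proved that
the order is a square, and Feng \cite{Fen20} and Carmeli-Feng \cite{CF25} proved
that the Artin-Tate pairing is alternating. Under the analogy between surfaces over
finite fields and five-manifolds, the two theorems correspond to the realization of
linking forms by Smale \cite{Sma62} and Barden \cite{Bar65}.

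Earlier work on the inverse problem mostly concerns subgroups or orders.
Large subgroups of Tate-Shafarevich groups have been constructed since Cassels
\cite{Cas64}, and the recent preprint \cite{Pre26} gives elliptic curves over
function fields whose Tate-Shafarevich group contains a prescribed finite abelian
group. Konstantinou \cite{Kon24} realized every order modulo squares for abelian
varieties over $\Q$. Examples of Jacobians with non-alternating pairing, including
examples with $\Sha(J) \cong \Z/2$, are in \cite{PS99}.

Both proofs compare $\Sha(J)$ with the Brauer group of a regular model $X$ of $Y$,
following Artin, Grothendieck \cite{Gro68}, Milne \cite{Mil82} and
Gonz\'alez-Avil\'es \cite{GA03}. The order formula of \cite{LLR05} (see also
\cite{Gei20}) shows that local indices of $Y$ make $\Br(X)$ larger than $\Sha(J)$,
and that the global index has the opposite effect. We use each effect once, and the
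main point is to determine the resulting group extensions.
For Theorem \ref{thmbrauer}, we take a torsor under a constant elliptic curve, and
split the extension by a base change in which the bad places are inert.
For Theorem \ref{mainthm}, we fiber the same surface in a different way, by a pencil
whose local and global indices are prescribed.

The method does not settle the inverse problem for elliptic curves, or for
Jacobians over function fields of positive genus. The pencils have large genus, and
their base is necessarily the projective line.

\begin{Notation}
	We fix a finite field $k = \F_{q}$ of characteristic $p$ and put $K = k(t)$.
	For a place $v$ of $K$, we write $K_{v}$ for the completion, $k(v)$ for the
	residue field and $\deg(v) = [k(v) : k]$. We identify $\Br(K_{v})$ with $\Q/\Z$.
	A surface means a smooth projective geometrically connected surface over $k$.
	Its Brauer group depends only on its function field \cite[III, \S 7]{Gro68}.

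	The index of a curve over a field is the greatest common divisor of the degrees
	of its closed points. For a curve $Y$ over $K$, we set
	$Y_{v} = Y \times_{K} K_{v}$, and denote the indices of $Y$ and $Y_{v}$ by
	$\delta$ and $\delta_{v}$. Thus $\delta_{v}$ divides $\delta$.
\end{Notation}


\section{Skew-symmetric pairings}

We recall the classification of skew-symmetric pairings on finite abelian groups,
which is due to Wall \cite{Wal63} and Barden \cite{Bar65}.

For a finite abelian group $H$, let $\Hyp(H)$ be the group
$H \times \Hom(H, \Q/\Z)$ with its standard alternating pairing. Every perfect
alternating pairing is of this form. Let $W_{0}$ be $\Z/2$ with its non-zero
pairing. For $n \ge 1$, let $W_{n}$ be $(\Z/2^{n})^{2}$ with a basis $a, b$ such that
	\[
		\pair{a}{a} = 0, \qquad \pair{a}{b} = - \pair{b}{a} = 2^{-n},
		\qquad \pair{b}{b} = 1/2.
	\]

Let $B$ be a finite abelian group with a perfect skew-symmetric pairing.
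The map $x \mapsto \pair{x}{x}$ is a homomorphism killed by $2$. Hence it equals
$\pair{x}{c}$ for a unique $c \in B[2]$, called the characteristic element.

\begin{Lem} \label{lem: forms}
	For some finite abelian group $H$, we have
		\[
			B \cong
			\begin{cases}
				\Hyp(H) & \text{if } c = 0, \\
				\Hyp(H) \perp W_{0} & \text{if } \pair{c}{c} \ne 0, \\
				\Hyp(H) \perp W_{n} & \text{if } c \ne 0 \text{ and } \pair{c}{c} = 0,
			\end{cases}
		\]
	where in the last case $n$ is the least integer with $c \notin 2^{n} B$.
\end{Lem}

\begin{proof}
	The pairing is alternating on $c^{\perp}$, which gives the first two cases.
	In the third, write $c = 2^{n-1} a$. Then $\pair{a}{a} = 0$: this is the
	hypothesis if $n = 1$, and follows from
	$\pair{a}{a} = \pair{a}{c} = 2^{n-1} \pair{a}{a}$ otherwise.
	Since $c \notin 2^{n} B = B[2^{n}]^{\perp}$, there is $b \in B[2^{n}]$ with
	$\pair{c}{b} = 1/2$. After multiplying $b$ by an odd integer, $a$ and $b$
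	generate a copy of $W_{n}$. It contains $c$, so its orthogonal complement is
	alternating.
\end{proof}


\section{Brauer groups and Tate-Shafarevich groups}

In this section we put the comparison between the two groups into the form in which
we use it. Sequences of this kind appear in \cite{Mil82}, \cite{GA03} and
\cite{Gei20}.

Let $Y$ be a smooth projective geometrically connected curve of genus $g \ge 1$ over
$K$, with Picard scheme $P$ and Jacobian $J$. Let $X$ be a surface with function
field $K(Y)$. Denote the class of $\Pic^{1}_{Y/K}$ in $H^{1}(K, J)$ by $y$, and its
image in $H^{1}(K_{v}, J)$ by $y_{v}$. The order of $y$ generates the group of
degrees of elements of $P(K)$, so it divides $\delta$. Similarly, the order of
$y_{v}$ divides $\delta_{v}$.

Let $F$ be $K$ or $K_{v}$. The Brauer group of a proper curve over a separably closed
field vanishes \cite[III, Corollaire 5.8]{Gro68}, and $H^{3}(F, \mathbf{G}_{m}) = 0$.
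Hence there is an exact sequence
	\begin{equation} \label{eq: HS}
		0 \to \Pic(Y_{F}) \to P(F) \to \Br(F) \to \Br(Y_{F}) \to H^{1}(F, P) \to 0,
	\end{equation}
in which $H^{1}(F, P) = H^{1}(F, J) / \Z y$. We use the following three results.

\begin{enumerate}
	\item[(A)]
		The kernel of $\Br(K_{v}) \to \Br(Y_{v})$ is $\delta_{v}^{-1} \Z / \Z$.
		The order of $y_{v}$ divides $g - 1$, and equals $\delta_{v}$ if $g = 1$.
		This is \cite[Theorems 3 and 7]{Lic69}. It holds in characteristic $p$ by
		the local duality of \cite[Chapter III, Theorem 7.8]{Mil06};
		see \cite[\S 8]{PS99}.
	\item[(B)]
		The sequence $0 \to \Br(X) \to \Br(Y) \to \bigoplus_{v} \Br(Y_{v})$ is exact
		\cite[Lemma 2.6]{Mil82}.
	\item[(C)]
		If $\Sha(J)$ is finite, then the Cassels-Tate pairing on it is perfect and
		skew-symmetric, with characteristic element $c = (g-1) y$. We have
		$\pair{c}{c} \ne 0$ if and only if the number of places with
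		$\delta_{v} \nmid g - 1$ is odd
		\cite[Corollary 4, Theorems 5 and 11]{PS99}.
\end{enumerate}

Define
	\begin{gather*}
		R(Y) = \{ a \in \Br(K) \mid \delta_{v} a_{v} = 0 \text{ for all } v \}, \\
		S(Y) = \Ker \Bigl( H^{1}(K, P) \to \prod_{v} H^{1}(K_{v}, P) \Bigr).
	\end{gather*}
Assume that there is a place $v_{0}$ such that $\delta_{v} \mid \delta_{v_{0}}$ for
all $v$. Let $\Br'(Y)$ be the group of classes in $\Br(Y)$ that vanish on $Y_{v}$ for
$v \ne v_{0}$, and whose restriction to $Y_{v_{0}}$ comes from $\Br(K_{v_{0}})$.
By (A), this restriction defines a homomorphism
	\[
		\theta \colon \Br'(Y) \to \Q / \delta_{v_{0}}^{-1} \Z.
	\]
Its kernel is $\Br(X)$ by (B), and contains the image of $R(Y)$.

\begin{Prop} \label{prop: sequence}
	There is an exact sequence
		\[
			0 \to \Pic(Y) \to P(K) \to R(Y) \to \Br'(Y) \to S(Y) \to 0.
		\]
	The image of $\theta$ lies in $\delta^{-1} \Z / \delta_{v_{0}}^{-1} \Z$.
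\end{Prop}

\begin{proof}
	Exactness at the first three terms follows from \eqref{eq: HS} and (A).
	An element of $\Br'(Y)$ that vanishes in $S(Y)$ comes from some $a \in \Br(K)$
	with $\delta_{v} a_{v} = 0$ for $v \ne v_{0}$. Since $\sum_{v} a_{v} = 0$, we
	also have $\delta_{v_{0}} a_{v_{0}} = 0$, so $a \in R(Y)$.

	Lift an element of $S(Y)$ to $b \in \Br(Y)$. Its restriction to $Y_{v}$ comes
	from some $a_{v} \in \Br(K_{v})$, which by (B) can be taken to be zero for almost
	all $v$. There is $a \in \Br(K)$ with these components at all $v \ne v_{0}$, and
	then $b - a \in \Br'(Y)$. This proves surjectivity.

	Finally, let $b \in \Br'(Y)$ restrict to the constant class $a_{v_{0}}$ on
	$Y_{v_{0}}$. Evaluate $b$ on a zero-cycle of degree $\delta$, which by Bertini's
	theorem may be chosen with separable support. The result is an element of
	$\Br(K)$ with component $\delta a_{v_{0}}$ at $v_{0}$ and zero elsewhere.
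	Hence $\delta a_{v_{0}} = 0$.
\end{proof}

\begin{Cor} \label{cor: one place}
	Assume that $\delta_{v} = 1$ for $v \ne v_{0}$ and that $y_{v_{0}} = 0$.
	Then $y$ is an element of $\Sha(J)$ of order $\delta$, and there is an exact
	sequence
		\[
			0 \to \Br(X) \to \Sha(J) / \Z y \to \delta^{-1} \Z / \delta_{v_{0}}^{-1} \Z.
		\]
	In particular, $\Br(X) \cong \Sha(J)$ if $\delta = 1$.
\end{Cor}

\begin{proof}
	The reciprocity law gives $R(Y) = 0$. Hence $\Pic(Y) = P(K)$, so that $y$ has
	order $\delta$, and $\Br'(Y) \cong S(Y)$. As all $y_{v}$ vanish, we have
	$S(Y) = \Sha(J) / \Z y$.
\end{proof}


\section{Curves of genus one}

We now construct surfaces with prescribed Brauer group. Write
	\[
		H = \Z / m_{1} \times \dots \times \Z / m_{r},
	\]
let $m \ge 4$ be a common multiple of the $m_{i}$, and set $m_{0} = m$.

\begin{Lem} \label{lem: inert}
	There is a separable extension $K' = k(u)$ of $K$ of degree $m$ such that, for
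	every finite extension $k_{1} / k$, infinitely many places $v$ of $K$ with
	$k_{1} \subseteq k(v)$ are inert in $K'$.
\end{Lem}

\begin{proof}
	Choose an irreducible polynomial $f \in k[u]$ of degree $m - 2$, and put
		\[
			t = (u - 1)^{2} f(u) / u^{m-1}.
		\]
	This function has degree $m$, and it is separable because it has a simple pole.
	The inertia group at $t = \infty$ has orbits of lengths $m - 1$ and $1$, so the
	geometric monodromy group is doubly transitive. The inertia group at $t = 0$ has
	orbits of lengths $2, 1, \dots, 1$, so it contains a transposition. Hence the
	geometric monodromy group is the symmetric group $S_{m}$. If $L$ is the Galois
	closure of $K' / K$, it follows that
	$\Gal(L k_{1} / K) = S_{m} \times \Gal(k_{1} / k)$.
	Apply the Chebotarev density theorem to $(\sigma, 1)$, where $\sigma$ is an
	$m$-cycle.
\end{proof}

Let $E$ be an ordinary elliptic curve over $k$, for instance one with Frobenius
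trace $1$, and put $e = \# E(k)$. We have $E(K) = E(k)$, and
	\[
		\Sha(E_{K}) \cong \Br(E \times \mathbb{P}^{1}) \cong \Br(E) = 0
	\]
by Corollary \ref{cor: one place}. The same holds over $K'$.
Since $E$ is ordinary, it has a point of order $e m$ over a finite extension of $k$.
By Lemma \ref{lem: inert}, we can choose distinct places $v_{0}, \dots, v_{r}$ that
are inert in $K'$ and such that each $E(k(v_{i}))$ has a point of order $e m$.
Let $w_{i}$ be the place of $K'$ above $v_{i}$.

\begin{Lem} \label{lem: classes}
	For each $i$ there is $y_{i} \in H^{1}(K, E)$ whose localization has order
	$m_{i}$ at $v_{i}$ and is zero at all other places. Its restriction to $K'$ has
	the same property with $w_{i}$ in place of $v_{i}$.
\end{Lem}

\begin{proof}
	The group $H^{1}(K_{v}, E)$ is the Pontryagin dual of $E(K_{v})$
	\cite[Chapter III, Theorem 7.8]{Mil06}, so it contains the dual of $E(k(v))$.
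	Hence $H^{1}(K_{v_{i}}, E)$ has an element $\chi_{i}$ of order $e m_{i}$.
	Since $E(K)$ and $\Sha(E_{K})$ are finite, the cokernel of
		\[
			H^{1}(K, E) \to \bigoplus_{v} H^{1}(K_{v}, E)
		\]
	is dual to $E(K)$, by the Cassels-Tate dual exact sequence
	\cite[Main Theorem]{GAT07}. It is therefore killed by $e$, and we take for
	$y_{i}$ a preimage of $e \chi_{i}$. For the last statement, restriction to an
	unramified extension is injective on $H^{1}(K_{v}, E)$ because $E$ has good
	reduction \cite[Chapter I, Proposition 3.8]{Mil06}.
\end{proof}

Let $Y$ be the torsor under $E_{K}$ with class $y = y_{0} + \dots + y_{r}$.
Put $Y' = Y \times_{K} K'$, and let $X'$ be a surface with function field $K'(Y')$.

\begin{Thm} \label{thm: Brauer}
	We have $\Br(X') \cong H \times H$.
\end{Thm}

\begin{proof}
	By (A), the local index of $Y$ is $m_{i}$ at $v_{i}$ and $1$ elsewhere, and
	likewise for $Y'$ and the $w_{i}$. Thus Proposition \ref{prop: sequence} applies
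	to $(Y, v_{0})$ and to $(Y', w_{0})$. Since each $m_{i}$ divides $m_{0}$, we have
		\[
			R(Y') \cong
			\Ker \Bigl( \bigoplus_{i=0}^{r} m_{i}^{-1} \Z / \Z \to \Q / \Z \Bigr)
			\cong H.
		\]
	The vanishing of $\Sha(E_{K})$ gives
		\[
			S(Y) = \Bigl( \bigoplus_{i=0}^{r} (\Z / m_{i}) \, y_{i} \Bigr) \Big/ \Z y
			\cong H.
		\]
	The same description holds over $K'$, so the restriction $S(Y) \to S(Y')$ is an
	isomorphism. On the other hand, the restriction $R(Y) \to R(Y')$ is zero, because
	it multiplies the local invariant at each $v_{i}$ by $m$.

	The groups $P(K)$ and $P(K')$ both have degree zero part $E(k)$ and group of
	degrees $m \Z$, so they are equal. Hence $P(K') \to R(Y')$ factors through the
	zero map $R(Y) \to R(Y')$. Proposition \ref{prop: sequence} now gives an exact
	sequence
		\begin{equation} \label{eq: extension}
			0 \to R(Y') \to \Br(X') \to S(Y').
		\end{equation}

	Consider the restriction $\res \colon \Br'(Y) \to \Br'(Y')$, and let
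	$b \in \Br'(Y)$. As $m$ kills $S(Y)$, the class $m b$ comes from $R(Y)$.
	Therefore
		\[
			\theta(\res b) = m \, \theta(b) = 0
			\quad \text{in } \Q / m^{-1} \Z,
		\]
	and $\res$ takes values in $\Br(X')$. It vanishes on the image of $R(Y)$, so it
	induces a homomorphism $S(Y) \to \Br(X')$. The composite with
	$\Br(X') \to S(Y')$ is the isomorphism found above. Thus the last map in
	\eqref{eq: extension} is a split surjection, and
	$\Br(X') \cong R(Y') \times S(Y')$.
\end{proof}


\section{Pencils with prescribed index}

The aim of this section is to fiber a given surface over the projective line in such
a way that all indices are under control.

Let $X$ be a surface. It has a closed point of odd degree by the Lang-Weil estimate.
After blowing up such a point, we may assume that $X$ has an ample divisor with odd
self-intersection. By Poonen's Bertini theorem \cite[Theorem 1.1]{Poo04}, a large odd
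multiple of this divisor is very ample and has two distinct smooth members $D$ and
$D'$. They are geometrically connected, and $D^{2}$ is odd.
Write $\Order(1) = \Order(D)$.

\begin{Prop} \label{prop: pencil}
	Let $n \ge 0$ and $\epsilon = 1$, or let $n = 1$ and $\epsilon = 2$.
	For every sufficiently large odd multiple $d$ of $2^{n}$, there is a pencil in
	$|d D|$ whose generic member $Y$ is a smooth geometrically connected curve over
	$K$ with function field $k(X)$, and satisfies
		\[
			\delta = 2^{n}, \qquad \delta_{\infty} = \epsilon, \qquad
			\delta_{v} = 1 \text{ for } v \ne \infty.
		\]
	If $n \ge 1$, then its genus satisfies $g - 1 \equiv 2^{n-1} \pmod{2^{n}}$.
\end{Prop}

\begin{proof}
	The last assertion follows from $2 g - 2 = d (d D^{2} + D \cdot K_{X})$, since
	$D \cdot K_{X} \equiv D^{2} \pmod{2}$.

	Put $D_{2} = D$. Put $D_{1} = D'$ if $\epsilon = 1$, and $D_{1} = D$ if
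	$\epsilon = 2$. Let $h_{i} \in H^{0}(X, \Order(1))$ define $D_{i}$, with
	$h_{1} = h_{2}$ if $\epsilon = 2$, and set
		\[
			G = h_{1} h_{2}^{d-1}, \qquad U = X \setminus (D_{1} \cup D_{2}).
		\]
	The pencil will be given by $t = F / G$ for a section $F$ of $\Order(d)$.
	We choose $F$ in Steps 1 and 2, and compute the indices in Steps 3--5.

\medskip
\noindent{\bf Step 1:}
	There is $F_{0} \in H^{0}(X, \Order(d))$ whose restriction to each $D_{i}$ has
	only simple zeros, and such that the degrees of all these zeros have greatest
	common divisor $2^{n}$.

\smallskip
	Assume that $\epsilon = 1$. Let $\Sigma$ be the finite scheme $D_{1} \cap D_{2}$,
	and trivialize $\Order(1)$ on $\Sigma$. Fix closed points $z, z'$ of
	$D_{1} \setminus \Sigma$ of degrees $2^{n} l$ and $2^{n} (l + 1)$ for some $l$.
	By the Chebotarev density theorem, every class of sufficiently large degree in
	the ray class group of $D_{i}$ with modulus $\Sigma$ contains a prime divisor.
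	Hence for large $d$ there are sections of $\Order(d)$ on $D_{1}$ and $D_{2}$,
	both equal to $1$ on $\Sigma$, with divisors $z + z' + z_{1}$ and $z_{2}$, where
	$z_{1}, z_{2}$ are closed points of large degree. Their degrees are divisible by
	$2^{n}$ because $d$ is. The two sections glue to a section on $D_{1} \cup D_{2}$,
	which extends to $X$ for large $d$. If $\epsilon = 2$, take $\Sigma$ empty and use
	only the first section.

\medskip
\noindent{\bf Step 2:}
	There is $F$, equal to $F_{0}$ on $D_{1} \cup D_{2}$, such that the function
	$t = F / G$ has only finitely many critical points on $U$, and such that, for
	every place $v \ne \infty$ with $\deg(v) \le 16$, the fiber of
	$t \colon U \to \mathbb{A}^{1}$ over $v$ has a smooth point of odd degree over
	$k(v)$.

\smallskip
	We decouple the partial derivatives as in \cite[Lemma 2.6]{Poo04}.
	The ring of functions on the affine surface $X \setminus D$ is the increasing
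	union of the spaces $V_{j} = h_{2}^{-j} H^{0}(X, \Order(j))$. Adding an element of
	$V_{d-2}$ to $F_{0} / G$ changes $F_{0}$ by a multiple of $h_{1} h_{2}$, so it is
	permitted.

	We first make some choices that do not depend on $d$. For the places $v$ in the
	statement, choose distinct closed points $z_{v} \in U$ whose degrees are odd
	multiples of $\deg(v)$. Choose functions $x_{1}, x_{2}$ on $X \setminus D$ with
	$d x_{1} \wedge d x_{2} \ne 0$. Choose a non-zero function $w$ on $X \setminus D$
	that vanishes at all $z_{v}$ and wherever $d x_{1} \wedge d x_{2}$ does.
	Let $Z$ be a finite set of closed points of $U \cap \{ w = 0 \}$ that contains the
	$z_{v}$ and meets every irreducible component.

	For a fixed large $j$, the space $V_{j}$ surjects onto
	$\prod_{z \in Z} \Order_{z} / \mathfrak{m}_{z}^{2}$. Adding an element of $V_{j}$
	to $F_{0} / G$, we obtain a function $t_{1}$ that has no critical point in $Z$ and
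	maps $z_{v}$ to $v$. Put
		\[
			t = t_{1} + (w g_{1})^{p} x_{1} + (w g_{2})^{p} x_{2},
			\qquad g_{1}, g_{2} \in V_{s}, \quad s = \lfloor d / 2 p \rfloor.
		\]
	Then $t - F_{0} / G \in V_{d-2}$ for large $d$. The functions $t$ and $t_{1}$
	agree to first order along $\{ w = 0 \}$. Hence $t$ has finitely many critical
	points there, and $z_{v}$ is a smooth point of the fiber over $v$.

	On $U \setminus \{ w = 0 \}$, the critical points are the common zeros of
		\[
			\partial t / \partial x_{i}
			= \partial t_{1} / \partial x_{i} + (w g_{i})^{p},
			\qquad i = 1, 2.
		\]
	Choose $g_{1} \in \{ 0, 1 \}$ such that $\partial t / \partial x_{1} \ne 0$.
	The polar divisor of this function has degree $O(d)$, so it vanishes on $O(d)$
	integral curves $C \subset U \setminus \{ w = 0 \}$. For each $C$, the $g_{2}$
	for which $\partial t / \partial x_{2}$ vanishes on $C$ lie in a single coset of
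	the kernel of $V_{s} \to k(C)$. This kernel has codimension greater than $s$,
	since $V_{1}$ contains a function whose restriction to $C$ is transcendental over
	$k$. The proportion of bad $g_{2}$ is therefore $O(d q^{-s})$, which is less than
	$1$ for large $d$.

\medskip
\noindent{\bf Step 3:}
	The generic member $Y$ is smooth and geometrically connected, and
	$\delta = 2^{n}$.

\smallskip
	A member $F = \lambda G$ with $\lambda \ne \infty$ meets $D_{1} \cup D_{2}$ only
	at the base points, which are the zeros in Step 1. It is smooth there because
	those zeros are simple. The rest of $Y$ is the generic fiber of
	$t \colon U \to \mathbb{A}^{1}$, which is smooth by Step 2. So $Y$ is smooth with
	function field $k(X)$. It is geometrically connected because it is ample.

	The base points give closed points of $Y$ whose degrees have greatest common
	divisor $2^{n}$. Any other closed point $\eta$ of $Y$ is the generic point of a
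	curve $C \subset X$. The restriction of $C$ to $Y$ is the sum of $\eta$ and a
	divisor supported on the base points, and it has degree $d D \cdot C$.
	Hence $2^{n}$ divides the degree of $\eta$.

\medskip
\noindent{\bf Step 4:}
	We have $\delta_{\infty} = \epsilon$.

\smallskip
	By Hensel's lemma, $\delta_{v}$ divides the degree over $k(v)$ of every smooth
	closed point of the member over $v$. If $\epsilon = 1$, the member $G = 0$ contains
	the geometrically integral curve $D_{1}$ with multiplicity one. It thus has smooth
	points of coprime degrees, and $\delta_{\infty} = 1$.

	Let $\epsilon = 2$, so that $G = h_{2}^{d}$ with $d$ even. A point of $Y$ over a
	finite extension $L / K_{\infty}$ extends to an $\Order_{L}$-point of $X$ at which
	$F = t h_{2}^{d}$. Its reduction lies on $D$, since $t$ has a pole. If the
	reduction is a base point, then the residue degree of $L / K_{\infty}$ is even.
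	Otherwise $F$ is a unit, and the ramification index is divisible by $d$.
	So $\delta_{\infty}$ is even, and it divides $\delta = 2$.

\medskip
\noindent{\bf Step 5:}
	We have $\delta_{v} = 1$ for $v \ne \infty$.

\smallskip
	Otherwise $\delta_{v}$ is even, and the member $C_{v}$ over $v$ has no smooth
	point of odd degree. By Step 2, it suffices to show that this forces
	$\deg(v) \le 16$.

	The curve $C_{v}$ is smooth outside a finite set. By the Lang-Weil estimate, each
	of its irreducible components splits into an even number of geometric components,
	which Frobenius permutes cyclically. Taking every second one, we write
	$C_{v} = C' + C''$ over $\overline{k}$, where $C'$ and $C''$ have no common
	component and $D \cdot C' = D \cdot C''$. The Hodge index theorem gives
	$(C' - C'')^{2} \le 0$, whence
		\[
			4 \, C' \cdot C'' \ge (C' + C'')^{2} = d^{2} D^{2}.
		\]
	Let $\Lambda \subset U_{\overline{k}}$ be the finite scheme of zeros of the
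	differential of $t$. The scheme $C' \cap C''$ lies in $U_{\overline{k}}$, because
	$C_{v}$ is smooth at the base points, and it is a subscheme of $\Lambda$ by the
	Leibniz rule. The $\deg(v)$ conjugate fibers are disjoint in $U_{\overline{k}}$.
	Hence $\Lambda$ has length at least $\deg(v) \, d^{2} D^{2} / 4$.

	For an upper bound, note that $\Lambda$ is the zero scheme in $U_{\overline{k}}$
	of the section $\omega = G \, d F - F \, d G$ of $\Omega^{1}_{X}(2 d)$.
	Fix $\gamma$ such that the twisted tangent bundle $T_{X}(\gamma)$ is globally
	generated. Contracting $\omega$ with two general sections of $T_{X}(\gamma)$ over
	$\overline{k}$, we get two sections of $\Order(2 d + \gamma)$ that vanish on
	$\Lambda$ and have finitely many common zeros in $U_{\overline{k}}$.
	After removing the components $D_{i}$, their divisors meet properly and lie in
	systems $|j D|$ with $j \le 2 d + \gamma$. So $\Lambda$ has length at most
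	$(2 d + \gamma)^{2} D^{2}$. Therefore
		\[
			\deg(v) \le 4 (2 d + \gamma)^{2} / d^{2} < 17
		\]
	for large $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmbrauer}]
	Every group $H \times H$ occurs by Theorem \ref{thm: Brauer}. For the known
	converse, let $\Br(X)$ be finite and apply Proposition \ref{prop: pencil} with
	$n = 0$. Then $y = 0$ and $\Br(X) \cong \Sha(J)$ by Corollary
	\ref{cor: one place}, and this group has a perfect alternating pairing by (C).
\end{proof}


\section{Jacobians}

It remains to compute $\Sha(J)$ and its pairing for the pencils of
Proposition \ref{prop: pencil}. When $\epsilon = 1$, Corollary \ref{cor: one place}
embeds $\Br(X)$ in $\Sha(J) / \Z y$. We first show that this embedding lifts to
$\Sha(J)$.

\begin{Prop} \label{prop: lifting}
	Let $Y$ be as in Proposition \ref{prop: pencil} with $\epsilon = 1$.
	If $b \in \Br(X)$ has order $M$, then its image in $\Sha(J) / \Z y$ lifts to an
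	element of $\Sha(J)$ killed by $M$.
\end{Prop}

\begin{proof}
	Represent $b$ by an Azumaya algebra $\mathcal{A}$
	\cite[II, Corollaire 2.2]{Gro68}, and fix an isomorphism
	$\mathcal{A}^{\otimes M} \cong \End(\mathcal{V})$ for a vector bundle $\mathcal{V}$
	on $X$. By a splitting over an $X$-scheme $C$, we mean a vector bundle
	$\mathcal{E}$ on $C$ with an isomorphism $\mathcal{A}_{C} \cong \End(\mathcal{E})$.
	By Morita theory, two splittings differ by tensoring with a unique line bundle,
	and each splitting determines a line bundle $\mathcal{N}$ such that
		\[
			\mathcal{E}^{\otimes M} \cong \mathcal{V}_{C} \otimes \mathcal{N}
		\]
	as $\mathcal{A}_{C}^{\otimes M}$-modules. If $C$ is a projective curve over a
	separably closed field, not necessarily reduced, then $\Br(C) = 0$ and a splitting
	exists. Thus
		\[
			\nu(C) = \deg \mathcal{N} \bmod M
		\]
	is well defined, and it is unchanged by extension of the base field.

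	The invariant $\nu$ is constant on any pencil of curves on $X$ over an
	algebraically closed field. Indeed, a splitting over a closed fiber $C$ extends to
	all infinitesimal neighborhoods, since the obstructions lie in
	$H^{2}(C, \Order_{C}) = 0$. By Grothendieck's existence theorem, it extends over
	the completed local ring of the base. The degree of $\mathcal{N}$ is constant in
	this flat family, so $\nu(C)$ equals the value of $\nu$ on the geometric generic
	fiber. Applying this to the pencil spanned by $Y$ and the curve $d D$ over
	$\overline{K}$, we obtain
		\[
			\nu(Y_{K^{\sep}}) = \nu(d D) = d \cdot \nu(D).
		\]
	There are line bundles of every degree on $Y_{K^{\sep}}$. Hence we can choose a
	splitting $\mathcal{E}$ over $Y_{K^{\sep}}$ for which $d$ divides
	$\deg \mathcal{N}$.

	For $\sigma \in \Gal(K^{\sep} / K)$, let $z_{\sigma}$ be the line bundle with
	$\sigma \mathcal{E} \cong \mathcal{E} \otimes z_{\sigma}$ as splittings. It has
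	degree zero. The class $z \in H^{1}(K, J)$ of this cocycle lifts, up to sign, the
	image of $b$ under \eqref{eq: HS}. It lies in $\Sha(J)$ because all $y_{v}$ vanish.
	From $M z_{\sigma} = \sigma \mathcal{N} - \mathcal{N}$ we get
	$M z = (\deg \mathcal{N}) \, y$. This is zero, as $y$ has order $2^{n}$ and
	$2^{n}$ divides $d$.
\end{proof}

\begin{Thm} \label{thm: Jacobians}
	Assume that $\Br(X) \cong H \times H$ with $H$ finite, and let $Y$ be as in
	Proposition \ref{prop: pencil}. Then $\Sha(J)$ is finite, and as a group with
	pairing,
		\[
			\Sha(J) \cong
			\begin{cases}
				\Hyp(H) & \text{if } n = 0, \\
				\Hyp(H) \perp W_{0} & \text{if } \epsilon = 2, \\
				\Hyp(H) \perp W_{n} & \text{if } n \ge 1 \text{ and } \epsilon = 1.
			\end{cases}
		\]
\end{Thm}

\begin{proof}
	If $\epsilon = 2$, then the order of $y_{\infty}$ divides both
	$\delta_{\infty} = 2$ and the odd number $g - 1$, by (A). So $y_{\infty} = 0$ in
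	all cases, and Corollary \ref{cor: one place} applies with $v_{0} = \infty$.
	It shows that $\Sha(J)$ is finite and that $y$ has order $2^{n}$. By (C), the
	characteristic element is $c = 0$ if $n = 0$, and $c = 2^{n-1} y \ne 0$ if
	$n \ge 1$.

	If $n = 0$, then $\Sha(J) \cong H \times H$ and the pairing is alternating.

	If $\epsilon = 2$, then $\Sha(J) / \Z c \cong H \times H$. The only place with
	$\delta_{v} \nmid g - 1$ is $\infty$, so $\pair{c}{c} \ne 0$ by (C). Hence
	$\Sha(J) = c^{\perp} \perp \Z c$, where $c^{\perp} \cong H \times H$ is
	alternating.

	Now let $n \ge 1$ and $\epsilon = 1$. Applying Proposition \ref{prop: lifting} to
	generators of the cyclic factors of $\Br(X)$, we find a subgroup
	$B_{0} \subseteq \Sha(J)$ that maps isomorphically onto $\Br(X)$. Put
	$B_{1} = B_{0} \oplus \Z y$. By Corollary \ref{cor: one place}, the quotient
	$\Sha(J) / B_{1}$ is a cyclic $2$-group.

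	For a finite abelian group $A$ and $j \ge 1$, let $r_{j}(A)$ be the $2$-rank of
	$2^{j-1} A$. This is the number of cyclic factors of $A$ of order divisible by
	$2^{j}$. Since $2^{j-1} \Sha(J) / 2^{j-1} B_{1}$ is cyclic, we have
		\[
			r_{j}(B_{1}) \le r_{j}(\Sha(J)) \le r_{j}(B_{1}) + 1.
		\]
	Here $r_{j}(B_{1})$ is $2 r_{j}(H) + 1$ for $j \le n$, and $2 r_{j}(H)$ for
	$j > n$. All local indices are $1$, so $\pair{c}{c} = 0$ by (C), and every
	$r_{j}(\Sha(J))$ is even by Lemma \ref{lem: forms}. This determines these ranks,
	and gives an isomorphism of groups
		\[
			\Sha(J) \cong H \times H \times (\Z / 2^{n})^{2}.
		\]
	Comparing orders, we see that the inclusion
	$2^{n} B_{0} \subseteq 2^{n} \Sha(J)$ is an equality. As $B_{0} \cap \Z y = 0$, the
	element $c = 2^{n-1} y$ lies in $2^{n-1} \Sha(J)$ but not in $2^{n} \Sha(J)$.
	Lemma \ref{lem: forms} now gives $\Sha(J) \cong \Hyp(H') \perp W_{n}$ for some
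	$H'$, and the group structure shows that $H' \cong H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
	By Lemma \ref{lem: forms}, $B$ is one of the pairings listed in Theorem
	\ref{thm: Jacobians}, for some $H$. Theorem \ref{thm: Brauer} provides a surface
	with Brauer group $H \times H$, to which we apply Proposition \ref{prop: pencil}
	and Theorem \ref{thm: Jacobians}. The genus of $Y$ tends to infinity with $d$.
\end{proof}


\end{document}
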